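\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\1}{\mathbf 1}
\newcommand{\trel}{T_{\mathrm{rel}}}
\newcommand{\tbp}{\tau^{\mathrm{BP}}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\peb}{peb}

\begin{document}
\title{Sharp thresholds for rooted and semi-directed critical KCM}
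\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Critical kinetically constrained models (KCM) in two dimensions fall into seven classes, in each of which the order of magnitude of the logarithm of the infection time $\tau_0$ is known. The leading constant was known only for the isotropic FA-2f model. We determine it for models in four further classes.

For every critical family with infinitely many stable directions we bound $\log_2\tau_0$ from below and above by $\theta^2/4$, for two versions $\theta$ of the cost of a bootstrap percolation droplet. The two bounds agree for a class of families which includes all nearest-neighbour ones, and then $\log_2\tau_0$ is asymptotic to the square of the corresponding bootstrap percolation quantity. In particular, the Duarte-KCM satisfies $\log\tau_0\sim\log^4(1/q)/(64q^2\log 2)$. We also find the constant for balanced rooted and for semi-directed models with finitely many stable directions. All results hold for the relaxation time too.
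\end{abstract}

\section{Introduction and results}

\subsection{Kinetically constrained models}
KCM are reversible spin dynamics in which a site may change only when enough sites around it are infected. They were designed to imitate the slowing down of a liquid near the glass transition (see \cite{HT}). We work on $\Z^2$, in the generality of \cite{CMRT}.

A \emph{configuration} is a set $\eta\subset\Z^2$ of \emph{infected} sites. Under the measure $\mu$ each site is infected independently with probability $q$. An \emph{update family} $\cU$ is a finite collection of finite nonempty subsets of $\Z^2\setminus\{0\}$, its \emph{rules}. Set $c_x(\eta)=1$ if $x+U\subset\eta$ for some $U\in\cU$, and $c_x(\eta)=0$ otherwise. Flipping the state of $x$ is \emph{legal} if $c_x=1$. In the $\cU$-KCM each site with $c_x=1$ is resampled from $\mu$ at rate one. The Dirichlet form is $\cD=\cD_{\Z^2}$, where
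\[\cD_V(f)=\sum_{x\in V}\mu(c_x\var_xf).\]
The \emph{relaxation time} $\trel$ is the least constant such that $\var f\le\trel\cD(f)$ for all local $f$. The \emph{infection time} $\tau_0$ is the first time when the origin is infected in the stationary process.

All asymptotics are for $q\to0$, implicit constants may depend on $\cU$, and w.h.p.\ means with probability tending to one. \emph{We write $\tau$ for any of $\tau_0$, $\bbE_\mu[\tau_0]$ and $\trel$}; statements about random times hold w.h.p. Since $\bbE_\mu[\tau_0]\le\trel/q$ \cite[(2.8)]{MMT}, it will suffice to bound $\tau_0$ from below and $\trel$ from above.

\subsection{Bootstrap percolation and universality}
In \emph{bootstrap percolation} all sites with $c_x=1$ become infected at each integer time, and nothing heals. Let $\tbp$ be the infection time of the origin, starting from $\mu$. We write $[A]_V$ for the set eventually infected from $A$ when only sites of $V$ may be added, and $[A]=[A]_{\Z^2}$. A set is \emph{closed} if $[A]=A$. Subsets of $\mathbb R^2$ are identified with their lattice points.

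The following notions come from \cite{BSU,BDMS}. A unit vector $u$ is \emph{stable} if $\bbH_u=\{x:\langle x,u\rangle<0\}$ contains no rule. The family is \emph{critical} if every open semicircle contains a stable direction and some open semicircle contains finitely many. The \emph{difficulty} of an isolated stable direction $u$ is the least size of a set $Z$ such that $[\bbH_u\cup Z]\setminus\bbH_u$ is infinite. Unstable directions have difficulty $0$, and the remaining ones $\infty$. The difficulty $\alpha$ of $\cU$ is the minimum, over open semicircles, of the largest difficulty in the semicircle. A direction is \emph{hard} if its difficulty exceeds $\alpha$. The family is \emph{unbalanced} if two opposite directions are hard, and \emph{balanced} otherwise. Bollob\'as, Duminil-Copin, Morris and Smith \cite{BDMS} proved that
\begin{equation}\label{eq:BDMS}
\log\tbp=\begin{cases}\Theta(q^{-\alpha})&\text{if $\cU$ is balanced,}\\ \Theta(q^{-\alpha}\log^2(1/q))&\text{if $\cU$ is unbalanced.}\end{cases}
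\end{equation}
The constant is known in special cases \cite{Hol,Duarte,DCH}.

\subsection{Universality for KCM}
Call $\cU$ \emph{rooted} if two non-opposite directions are hard, \emph{semi-directed} if exactly one direction is hard, and \emph{isotropic} if none is. Following \cite{MT,MMT,MaMT,HMaT,HMT}, Hartarsky and Mar\^ech\'e \cite{HM} and Hartarsky \cite{Har} arrived at the classification in Table~\ref{tab}. (In class (e) the upper bound of \cite{Har} is proved in full for rules contained in the axes, and up to a factor $\log\log\log(1/q)$ in general.)

\begin{table}[h]
\centering
\begin{tabular}{c|l|l|l}
&stable directions&type&order of $\log\bbE_\mu[\tau_0]$\\\hline
(a)&infinitely many&unbalanced&$q^{-2\alpha}\log^4(1/q)$\\
(b)&infinitely many&balanced&$q^{-2\alpha}$\\
(c)&finitely many&unbalanced rooted&$q^{-\alpha}\log^3(1/q)$\\
(d)&finitely many&unbalanced, not rooted&$q^{-\alpha}\log^2(1/q)$\\
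(e)&finitely many&balanced rooted&$q^{-\alpha}\log(1/q)$\\
(f)&finitely many&semi-directed&$q^{-\alpha}\log\log(1/q)$\\
(g)&finitely many&isotropic&$q^{-\alpha}$
\end{tabular}
\caption{The seven classes of critical KCM.}\label{tab}
\end{table}

To our knowledge, the only critical KCM with a known leading constant is FA-2f, in class (g), for which Hartarsky, Martinelli and Toninelli \cite{FA} proved $\log\tau_0\sim\pi^2/(9q)$. An extension to other symmetric isotropic families is anticipated in \cite{DCH}. For the Duarte-KCM, in class (a), the best result is the order of magnitude \cite{MaMT}.

\subsection{Results}
The semicircle defining $\alpha$ can be taken with rational endpoints, since irrational endpoints are unstable and so can be perturbed. After applying an automorphism of $\Z^2$, we therefore assume that all directions with positive first coordinate have difficulty at most $\alpha$. Set
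\[K=\lceil \exp(\log^3(1/q))\rceil,\qquad w=\lceil q^{-\alpha}\log^4(1/q)\rceil,\qquad Q=[-K,K]\times[-2w,2w].\]
We measure the cost of a droplet in two ways:
\[2^{-\theta_-}=\mu(\tbp=K),\qquad 2^{-\theta_+}=\mu\big([-w,w]^2\subset[\eta\cap Q]_Q\big).\]
The first event says that infection reached the origin after a long journey. The second says that it filled a large square.

\begin{thm}\label{th:general}
Let $\cU$ be critical with infinitely many stable directions. Then $\theta_\pm=O(q^{-\alpha}\log^2(1/q))$ and
\begin{gather*}
\frac{\theta_-^2}{4}-O\big(q^{-\alpha}\log^{5}(1/q)\big)\le\log_2\tau\le\frac{\theta_+^2}{4}+O\big(q^{-\alpha}\log^{10}(1/q)\big),\\
\frac{\theta_-}{2}-O(\log K)\le\log_2\tbp\le\frac{\theta_+}2+O(\log K).
\end{gather*}
In particular, if $\theta_+\sim\theta_-$, then $\log_2\tau\sim(\log_2\tbp)^2$.
\end{thm}

Write $\mathsf E_k=\{e_1,2e_1,\dots,ke_1\}$, and define $\mathsf W_k,\mathsf N_k,\mathsf S_k$ likewise with $-e_1,e_2,-e_2$. A critical family is \emph{of Duarte type} if
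\begin{itemize}
\item it contains $\mathsf W_1\cup\mathsf N_1$ and $\mathsf W_1\cup\mathsf S_1$, and $-e_1$ is stable;
\item for each rule $U$, the set $U\cup\{0\}$ is connected when diagonal steps are allowed.
\end{itemize}
Such a family has $\alpha=1$. Up to rotation, every critical family whose rules consist of nearest neighbours of the origin is of Duarte type.

\begin{thm}\label{th:type}
If $\cU$ is of Duarte type and has infinitely many stable directions, then $\theta_+=\theta_-+O(\log K)$. Hence
\[\log_2\tau=(\log_2\tbp)^2+O\big(q^{-1}\log^{10}(1/q)\big).\]
\end{thm}

\begin{cor}\label{cor}
For the Duarte model, with rules $\mathsf W_1\cup\mathsf N_1$, $\mathsf W_1\cup\mathsf S_1$, $\mathsf N_1\cup\mathsf S_1$,
\[\log\tau\sim\frac{1}{64\log2}\cdot\frac{\log^4(1/q)}{q^2}.\]
For the three-corner model, with rules $\mathsf W_1\cup\mathsf N_1$, $\mathsf W_1\cup\mathsf S_1$, $\mathsf E_1\cup\mathsf S_1$,
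\[\log\tau\sim\frac{\pi^4}{36\log 2}\cdot\frac1{q^2}.\]
\end{cor}

We turn to finitely many stable directions. For integers $1\le a\le b$ with $b\ge2$ let
\[\cU_{a,b}=\{\mathsf W_1\cup\mathsf S_1,\ \mathsf W_b\cup\mathsf N_1,\ \mathsf E_1\cup\mathsf S_a,\ \mathsf E_b\cup\mathsf N_a\}.\]
The stable directions are $e_1,e_2,-e_1,-e_2$, with difficulties $1,1,a,b$. So the class is (e) if $a\ge2$ and (f) if $a=1$.

\begin{thm}\label{th:finite}
For the family $\cU_{a,b}$ we have
\[\log\tau\sim\frac{(a-1)\pi^2}{3\log 2}\cdot\frac{\log(1/q)}{q}\quad\text{if }a\ge2,\qquad
\log\tau\sim\frac{\pi^2}{3\log 2}\cdot\frac{\log\log(1/q)}{q}\quad\text{if }a=1.\]
\end{thm}

\subsection{Comments}
The three-corner model, $\cU_{2,2}$ and $\cU_{1,2}$ are the representatives of classes (b), (e) and (f) in \cite[Figure~1]{HM}. Together with the Duarte model, they give a sharp threshold in four of the five classes whose lower bounds are proved in \cite{HM}. Beyond the standard inequality $\bbE_\mu[\tau_0]\le\trel/q$, we use no earlier KCM result. From bootstrap percolation we import \eqref{eq:BDMS} and, for the explicit constants, \cite{Hol,Duarte}.

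We do not obtain a sharp threshold for every critical family. In classes (a) and (b), Theorem~\ref{th:general} leaves a gap whenever $\theta_+\not\sim\theta_-$. Such a gap is to be expected when droplets need not be full: a dilated family acts separately on several cosets, and $\theta_+$ charges for all of them. We do not know whether $\log_2\tau\sim(\log_2\tbp)^2$ holds throughout these two classes. In classes (e) and (f) we treat only $\cU_{a,b}$, and classes (c) and (d) are not addressed.

\subsection{Organisation of the paper}
Section~\ref{sec:outline} describes the ideas and their origins. Sections~\ref{sec:lower} and~\ref{sec:upper} prove the two halves of Theorem~\ref{th:general}. Section~\ref{sec:appl} deduces Theorem~\ref{th:type} and Corollary~\ref{cor}, and Section~\ref{sec:finite} proves Theorem~\ref{th:finite}. The bootstrap percolation lemmas behind Theorem~\ref{th:general} are proved in the appendices.

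\section{Outline of the proof}\label{sec:outline}
As in \cite{MMT,HMaT,HM}, we think of droplets as the particles of an East model of density $2^{-\theta}$. To travel the typical distance $2^{\theta/2}$ between droplets, one must at some point hold an auxiliary droplet at each distance $2^j$, $j\le\theta/2$. The $j$-th has about $4^j$ possible positions, so the total cost is
\[\prod_{j\le\theta/2}2^\theta4^{-j}\approx2^{\theta^2/4}.\]
For the two-dimensional East model this was proved by Chleboun, Faggionato and Martinelli \cite{CFM}. The bottleneck of \cite{HM} has $3^j$ in place of $2^j$, ignores the positions, and uses droplets too small to carry the full cost $\theta$.

For the lower bound we replace droplets by \emph{marked sites}, defined with an infected half-plane as boundary condition (a device from \cite{MaMT,HMaT}). The new point is that marked sites obey an East rule \emph{exactly}: a mark can appear or vanish only if there is a higher mark nearby. Errors therefore do not accumulate, and we can run a variant of the deletion algorithm of \cite{CFM}.

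For the upper bound we must create a droplet from a neighbouring one at cost $2^{o(\theta^2)}$, knowing nothing about the inner structure of either. We observe that whatever bootstrap percolation infects inside a thin set can be infected by the KCM with few extra infections. This is an instance of reversible pebbling \cite{Ben,Kra}. A dyadic recursion then gives the product above. Its moves only add infections, so they never spoil a good environment.

For Theorem~\ref{th:finite} the East mechanism operates over a polynomial range of scales at most, and only the number of droplets matters. We refine the induction of \cite{CDG,Mar,HM}, reducing the distance that $n$ droplets can travel from $3^n$ to $O(n2^n)$. The matching upper bound follows the East-extensions of \cite{Har}, on a finer sequence of scales.

\section{East dynamics of droplets: lower bound}\label{sec:lower}

\subsection{Setting and preliminaries}
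Distances are for the supremum norm $|\cdot|$, with balls $B(x,r)$. Let $R$ be the largest norm of an element of a rule. Connectedness refers to the relation $|x-y|\le R$. An event is \emph{increasing} if adding infections preserves it. If an event $E$ depends on a finite set $V$, then by stationarity
\begin{equation}\label{eq:stat}
\bbP_\mu(\exists s\le t:\eta(s)\in E)\le(1+t|V|)\mu(E).
\end{equation}

\begin{defn}
Let $\Gamma$ be closed. A \emph{$\Gamma$-cluster} of $\eta$ is a nonempty connected set $X$, disjoint from $\Gamma$, with $X\subset[\Gamma\cup(\eta\cap X)]_X$. If $\Gamma=\varnothing$ we simply say \emph{cluster}.
\end{defn}
Every component of $[\Gamma\cup\eta]_V\setminus\Gamma$ is a $\Gamma$-cluster, and every $\Gamma$-cluster meets $\eta$. The next lemma goes back to \cite{AL}.

\begin{lem}\label{lem:AL}
A $\Gamma$-cluster of diameter at least $k\ge2R$ contains one of diameter in $[k,3k]$. The same holds with vertical extent in place of diameter.
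\end{lem}
\begin{proof}
Add its sites one at a time, so that each belongs to $\eta$ or is infected by $\Gamma$ and earlier sites. All components are $\Gamma$-clusters at each stage. The first one to reach diameter $k$ has diameter at most $2(k+R)$.
\end{proof}

For the rest of this section $\cU$ is critical with infinitely many stable directions. Choose a stable direction $u$ orthogonal to no element of any rule. Write $h(x)=\langle x,u\rangle$ for the \emph{height} of $x$, and $x^\perp$ for its orthogonal coordinate. There is $\delta>0$ such that every rule has an element $s$ with $h(s)>2\delta|s^\perp|$. A \emph{$\lambda$-region} is a set $\{x:h(x)\le g(x^\perp)\}$ with $g$ a $\lambda$-Lipschitz function. By the choice of $\delta$, all $2\delta$-regions are closed.

Let $d=\lceil q^{-1/4}\rceil$. A site $x$ is \emph{dense} if $B(x,3d)$ contains at least $q^{-1/13}$ infections. By the union bound this has probability at most $\exp(-q^{-1/13})$. The following is proved in Appendix~\ref{app:A}.

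\begin{lem}\label{lem:dense}
If $\Gamma$ is empty or a $\delta$-region, then every $\Gamma$-cluster of $\eta$ of diameter at least $d$ contains a dense site belonging to $\eta$.
\end{lem}

As in \cite{FA,HM}, we track the local infectability event $I=\{0\in[\eta\cap B(0,K^4)]\}$. It requires an infection in $B(0,d)$ or a dense site in $B(0,K^4)$, so $\mu(I)\to0$.

Call a site \emph{slow} if its bootstrap percolation infection time is exactly $K$. A site infected at time $t\ge1$ is within distance $R$ of one infected at time $t-1$. Hence
\begin{equation}\label{eq:BPlower}
\mu(\tbp\le t)\le\mu(I)+9R^2t^22^{-\theta_-}\qquad(t\ge1).
\end{equation}
This gives the lower bound on $\tbp$ in Theorem~\ref{th:general}. With \eqref{eq:BDMS}, it also gives $\theta_-=O(q^{-\alpha}\log^2(1/q))$.

\begin{defn}
Let $H_z=\{x:h(x)\le h(z)-K^3\}$. Let $Z_z(\eta)$ be the component of $z$, possibly empty, in
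\[[H_z\cup(\eta\cap B(z,K^4))]\setminus H_z.\]
The site $z$ is \emph{marked} if $\diam Z_z\ge K^2$. A cluster is \emph{large} if its diameter is in $[K^2,3K^2]$.
\end{defn}
Being marked is an increasing event, and all sites of a large cluster are marked. Let $N=\lceil q^{-3\alpha}\rceil$. Say that $\eta$ is \emph{tame at $z$} if there is a set of at most $N$ points such that every dense site of $B(z,K^5)$ is within distance $6d$ of it. The next lemma is also proved in Appendix~\ref{app:A}.

\begin{lem}\label{lem:marked}
Let $\eta$ be tame at $z$.
\begin{enumerate}
\item[(i)] If $z$ is marked, then $B(z,K^5)$ contains a slow site.
\item[(ii)] If $\diam Z_z\ge K^4/2$, then $B(z,2K^4)$ contains a marked site strictly higher than $z$.
\end{enumerate}
\end{lem}

\begin{lem}[East rule]\label{lem:East}
Let $\eta'=\eta\cup\{s\}$ with $c_s(\eta)=1$, and let $\eta'$ be tame at $z$. If $z$ is marked in $\eta'$ but not in $\eta$, then $|z-s|\le K^4$, and some strictly higher site of $B(z,2K^4)$ is marked in $\eta'$.
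\end{lem}
\begin{proof}
The site $s$ lies in $Z_z(\eta')\cap B(z,K^4)$, since otherwise $Z_z(\eta')$ would be an $H_z$-cluster of $\eta\cap B(z,K^4)$. Also $|s-z|>K^4-R$, since otherwise $s\in[\eta\cap B(z,K^4)]$ and $Z_z(\eta')=Z_z(\eta)$. So Lemma~\ref{lem:marked}(ii) applies.
\end{proof}

\subsection{The combinatorial bottleneck}
\begin{prop}\label{prop:lower}
W.h.p.\ $\log_2\tau_0\ge\theta_-^2/4-O(q^{-\alpha}\log^5(1/q))$.
\end{prop}

Set
\[L=2^{\theta_-/2}K^{-6},\qquad \Lambda=B(0,L),\qquad n=\lfloor\log_2(L/K^{34})\rfloor,\qquad L'=2^nK^{20}.\]
We may assume $n\ge2$, since otherwise the proposition is trivial. Call $z$ \emph{suspect} if $B(z,K^5)$ contains a slow site. This has probability at most $p=9K^{10}2^{-\theta_-}$, and these events are independent for sites at mutual distances greater than $K^6$. Note that $|\Lambda|p\le9L^2p=O(K^{-2})$.

A configuration is \emph{good} if the following three conditions hold.
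\begin{enumerate}
\item[(G1)] It is tame at every site of $\Lambda$.
\item[(G2)] At most $K^{13}$ sites of $\Lambda$ are suspect.
\item[(G3)] There are no $s\in\Lambda$ and suspect sites $y_1,\dots,y_n$, at mutual distances greater than $K^6$, with $|y_j-s|\le2^jK^{20}$ for all $j$.
\end{enumerate}
Let $S(\eta)$ be the set of marked sites in $\Lambda$. In a good configuration they are all suspect.

Fix a total order on $\Z^2$ refining the height, and call the maximum of a finite set its \emph{top}. List the pairs of sites of $\Lambda$ at distance at most $L'$, in order of nondecreasing distance. Given $S\subset\Lambda$, go through this list, and whenever both sites of a pair are still present delete the smaller one. Call the result $\Psi(S)$. This procedure acts separately on the components of $S$ for the relation $|x-y|\le L'$, and keeps the top of each. If $|S|\le K^{13}$, these components have diameter at most $L/K$.

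\begin{lem}\label{lem:invariant}
The set $\Psi(S(\eta))\cap B(0,L/2)$ is unchanged by a legal flip between two good configurations.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:lower}, assuming Lemma~\ref{lem:invariant}]
If (G1) fails, some $B(z,K^5)$ contains $N$ dense sites at mutual distances greater than $6d$. If (G2) fails, $\Lambda$ contains $N$ suspect sites at mutual distances greater than $K^6$. By independence, each has probability at most $|\Lambda|e^{-N}$, and $N\gg n^2$. Since $9\cdot4^nK^{40}p\le1$, condition (G3) fails with probability at most
\[|\Lambda|\prod_{j=1}^n9\cdot4^jK^{40}p\le|\Lambda|\prod_{j=1}^n4^{j-n}=|\Lambda|2^{-n(n-1)}.\]
Goodness depends only on $B(0,2L)$. By \eqref{eq:stat}, w.h.p.\ the process is good up to time $t=2^{n(n-1)}/L^5$.

At time $0$, w.h.p.\ $I$ fails and $\Lambda$ has no suspect site, so $S=\varnothing$. By Lemma~\ref{lem:invariant}, $\Psi(S)$ avoids $B(0,L/2)$ up to time $t$. So $B(0,L/4)$ contains no marked site during this period.

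Suppose that a legal flip at $s$ makes $I$ occur. As in Lemma~\ref{lem:East}, $|s|>K^4-R$, and $s$ lies in the component of the origin in $[\eta\cap B(0,K^4)]$. By Lemma~\ref{lem:AL} this component contains a large cluster, so some site of $B(0,K^4)$ is marked. Hence $I$ does not occur before time $t$, and $\tau_0\ge t$. Finally, $n=\theta_-/2-O(\log K)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:invariant}]
Let the flip infect $s$, and let $S\subset S'$ be the sets of marked sites before and after. Assume $S\ne S'$. By Lemma~\ref{lem:East}, $S'\setminus S\subset B(s,K^4)$. If $|s|>3L/4$, no component of $S'$ meets both $B(s,K^4)$ and $B(0,L/2)$, and we are done.

Otherwise let $T_0=S'\cap B(s,3K^4)$. By Lemma~\ref{lem:East} its top belongs to $S$. Start from $T=T_0$, and as long as some $y\in S'\setminus T$ is within distance $\diam T$ of $T$, add it to $T$. Call the step \emph{long} if this distance exceeds $K^6$. A long step at most doubles the diameter. By (G2), the other steps together add at most $K^{19}$. So as long as at most $j$ long steps have been made,
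\[\diam T\le2^j(6K^4+K^{19}),\qquad T\subset B(s,2^jK^{20}).\]
By (G3) there are fewer than $n$ long steps. The final set $T$ therefore has diameter at most $L'$, and its distance to $S'\setminus T$ exceeds $\diam T$. Its top lies in $S$, because $S'\setminus S\subset T_0$.

Run the deletion procedure on $S$ and on $S'$ through all pairs at distance at most $\diam T$. In both runs $T$ does not interact with its complement, and only its top survives. The complements of $T$ are equal in the two runs. So the runs agree from then on, and $\Psi(S)=\Psi(S')$.
\end{proof}

\section{East dynamics of droplets: upper bound}\label{sec:upper}

\subsection{Setting and preliminaries}
In this section $\cU$ is any critical family. Fix a finite set $\cS$ of rational directions. It contains $\pm e_1,\pm e_2$, all directions orthogonal to an element of a rule, and an unstable direction $u_*$ with positive first coordinate. Set
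\begin{gather*}
D_s=\{x:\langle x,u\rangle\le s\ \ \forall u\in\cS\},\qquad T=\lceil q^{-R-\alpha-1}\rceil,\\
e'=Te_1+e_2,\qquad V_s=[-2s,T+2s]\times[-2s,2s].
\end{gather*}
Then $D_s\subset[-s,s]^2$, and all sides of $D_s$ have length $\Theta(s)$. The following is proved in Appendix~\ref{app:B}.

\begin{lem}\label{lem:growth}
There is a constant $C$ such that for all integers $s\in[2C,w]$, with probability at least $1-CTe^{-q^\alpha s/C}$,
\begin{equation}\label{eq:steps}
D_s+e_1\subset[D_s\cup(\eta\cap D_{s+C})]_{D_{s+C}}\quad\text{and}\quad D_s+e'\subset[D_s\cup(\eta\cap V_s)]_{V_s}.
\end{equation}
Moreover, there is a site $z_*\in[D_w]_{V_w}$ with $\langle z_*,u_*\rangle>w+C$.
\end{lem}

An \emph{oriented path} is one with steps $e_1$ and $e'$. Take $s$ to be a large multiple of $q^{-\alpha}\log(1/q)$. Every site of $[-w,w]^2$ is joined to $y_0=(-3wT,-w)$ by an oriented path. W.h.p.\ the translates of \eqref{eq:steps} hold along all these paths. Infect the $O(s)$ sites of $y_0+D_s$ within distance $R$ of its complement; seen from outside, this is as good as infecting all of it. The Harris inequality now gives
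\begin{equation}\label{eq:apriori}
\theta_+=O(q^{-\alpha}\log^2(1/q)).
\end{equation}

Call $V$ \emph{thin} if it has $O(w)$ sites in each column, for a fixed large implicit constant. Set $\hat c_z(\eta)=1$ if $z\in[\eta\setminus\{z\}]_V$ for some thin $V\subset B(z,K^5)$, and $\hat c_z(\eta)=0$ otherwise.

\begin{lem}\label{lem:pebble}
We have $\mu(\hat c_z\var_zf)\le e^{O(w\log^2K)}\,\cD_{B(z,K^5)}(f)$.
\end{lem}
\begin{proof}
Let $\peb(V)$ be the least $k$ with the following property. For all $\eta$ and $x\in[\eta]_V$, legal flips lead from $\eta$ to $\eta\cup\{x\}$ through configurations $\eta\cup P$ with $P\subset V$ and $|P|\le k$. If $V_1$ and $V_2$ are at distance greater than $R$, then $\peb(V_1\cup V_2)\le\max_i\peb(V_i)$. We claim that also
\[\peb(V)\le\peb(V\setminus\{v\})+O(1).\]
Only the case $v\in[\eta]_V\setminus\eta$ needs proof, and then $v+U\subset[\eta]_{V\setminus\{v\}}$ for some rule $U$. Infect the sites of $v+U$ one after another within $V\setminus\{v\}$, flip $v$, and undo the earlier flips. This reaches $\eta\cup\{v\}$. Next infect $x$ within $V\setminus\{v\}$. Finally reverse the path from $\eta$ to $\eta\cup\{v\}$, keeping $x$ infected. Extra infections never make a flip illegal, so the claim follows.

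Removing the $R$ middle columns and iterating, we get $\peb(V)\le k=O(w\log K)$ for thin $V\subset B(z,K^5)$. For each $\eta\not\ni z$ with $\hat c_z(\eta)=1$, fix a self-avoiding legal path to $\eta\cup\{z\}$ as above. There are $K^{O(k)}$ possible sets $P$. This bounds both the length of a path and the number of paths using a given flip. Along a path, weights change by a factor of at most $q^{-k}$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

We also need a version of the long-range Poincar\'e inequality of Martinelli and Toninelli \cite{MT}.

\begin{lem}\label{lem:MT}
Order $\Z^2$ by the scalar product with a fixed direction, breaking ties lexicographically. Let $F_1,F_2$ be events depending on finite sets $V_1\subset V_2$ of sites preceding the origin, and let $F=F_1\cap F_2$. If $\sum_j(|V_j|+1)\mu(F_j^c)\le1/6$, then
\[\var f\le6\sum_x\mu(\1_{F+x}\var_xf).\]
\end{lem}
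\begin{proof}
Let $\mu_{<x}$ average over the sites preceding $x$, let $\nabla_x$ be the discrete derivative, and set $v_x=q(1-q)\mu((\mu_{<x}\nabla_xf)^2)$. In the product Fourier basis, $v_x$ is the weight of the sets with minimum $x$, so $\sum_xv_x=\var f$. Suppose that an event $E$ depends on a set $V$ preceding $x$. By Cauchy--Schwarz, $q(1-q)\mu((\mu_{<x}(\1_E\nabla_xf))^2)$ is at most $\mu(E)$ times the weight of the sets containing $x$ whose earlier sites all lie in $V$. That weight is at most $\sum_{y\in V\cup\{x\}}v_y$. Splitting according to the translates of $F$, $F_1^c$ and $F_1\setminus F_2$, we get
\[v_x\le3\mu(\1_{F+x}\var_xf)+3\sum_j\mu(F_j^c)\sum_{y\in x+(V_j\cup\{0\})}v_y.\]
Now sum over $x$.
\end{proof}

\subsection{The relaxation mechanism}
\begin{prop}\label{prop:upper}
We have $\log_2\trel\le\theta_+^2/4+O(q^{-\alpha}\log^{10}(1/q))$ and, w.h.p., $\log_2\tbp\le\theta_+/2+O(\log K)$.
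\end{prop}

In this subsection we use coordinates in the basis $(e_1,e')$ of $\Z^2$, and $\|\cdot\|$ is the supremum norm in these coordinates. Let $\rho=2^{-\theta_+}$ and $n=\lceil\theta_+/2+\log_2K\rceil$. By \eqref{eq:apriori}, $n=q^{-O(1)}$.

\paragraph{The environment.}
A site $y$ is \emph{open} if the translate by $y$ of \eqref{eq:steps} holds with $s=w$. This depends only on sites within $\|\cdot\|$-distance $K$, and fails with probability smaller than any power of $1/K$. The site $y$ is \emph{clear} if all sites within $\|\cdot\|$-distance $2K^2$ are open. It is \emph{seeded} if the translate by $y$ of the event defining $\theta_+$ holds.

Suppose that both coordinates of $z-y$ lie in $[K^2,K^4]$. Say that $y$ and $z$ are \emph{linked} if an oriented path of open sites joins $y+[0,K^2]^2$ to $z-[0,K^2]^2$. Consider the translates of one oriented path which run from $y+(t,K^2-t)$ to $z-(K^2-t,t)$, for multiples $t$ of $3K$ in $[0,K^2]$. They are at mutual distances at least $3K$, so they are open independently. Thus $y$ and $z$ fail to be linked with probability at most $2^{-K/3}$.

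Let $z_1=-z_*-K^3e_1$, and define \emph{cells} $C_i=z_1+K^3i+[0,K^3)^2$. A cell is \emph{relevant} if $i\in[-2n2^n,-1]^2$. The \emph{ports} of a cell are its sites at $\|\cdot\|$-distance greater than $3K^2$ from its complement. Let $S_i$ be the event that some port of $C_i$ is both clear and seeded. It is increasing, depends only on $C_i$, and has probability at least $\rho/2$. Let $G=G_1\cap G_2$, where:
\begin{itemize}
\item $G_1$ is the event that $z_1$ is clear and that the first inclusion in \eqref{eq:steps}, with $s=w$, holds at $-z_*-te_1$ for all $1\le t\le K^3$;
\item $G_2$ is the event that each relevant cell has a clear port, and that all pairs as above, taken among $z_1$ and the sites of relevant cells, are linked.
\end{itemize}
Both events are increasing. By the choice of $z_*$ and $z_1$, they depend only on $\bbH_{u_*}$.

Suppose that $G\cap S_i$ occurs, that $C_i$ is relevant, and that $j-i\in[n,3n]^2$. Then
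\begin{equation}\label{eq:reach}
\begin{aligned}
&\hat c_z=1\text{ for all }z\in y+Q,&&\text{if $y$ is a clear port of a relevant cell $C_j$;}\\
&\hat c_0=1,&&\text{if }j=0.
\end{aligned}
\end{equation}
Indeed, in the first case an open oriented path leads from the seeded port of $C_i$ to $z$, and carries $D_w$ along. In the second it leads to $z_1$, after which $D_w$ moves horizontally to $-z_*$ and infects the origin. Only a translate of $Q$ and the translates of $V_w$ along the path are used. Their union is thin, because each step $e'$ advances by $T$ columns.

\paragraph{Moves.}
A \emph{move} is a Markov kernel $P$ which only adds infections. Let $\|P\|$ be the supremum of the density of $\mu P$ with respect to $\mu$. With $\eta\sim\mu$ and $\eta'\sim P(\eta,\cdot)$, set
\[\cE(F,P)=\bbE\big[\1_F(\eta)(f(\eta')-f(\eta))^2\big].\]

To \emph{seed} a site $y$, go through $y+Q$ in a fixed order. Infect each healthy site with probability $(\pi-q)/(1-q)$, where $\pi$ is its probability of being infected under $\mu(\cdot\mid y\text{ seeded})$ given the states already decided. The Harris inequality gives $\pi\ge q$. At the end $y$ is seeded. If the input has law $\mu$, the law at each stage has density at most $1/\rho$.

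A \emph{block} of level $k$ and index $m\in\Z^2$ is the set of cells $A=2^km+[0,2^k)^2$. Let $S_A=\bigcup_{i\in A}S_i$. The move $P_A$ does nothing if $S_A$ occurs. Otherwise it picks a uniform cell of $A$ and seeds the first clear port of that cell, if there is one. If $P_A$ changes the configuration, the chosen cell is the only one in $A$ for which $S_i$ holds afterwards. Hence
\[\|P_A\|\le a_k:=1+4^{-k}K^6/\rho.\]
Let $P_0$ be the move which infects the origin, so that $\|P_0\|=1/q$.

Let $I_k=[n+k,3n-k]^2$. Define $M_k$ as the maximum of the following quantities, over level $k$ blocks $A,A'$ of relevant cells, with indices $m,m'$:
\[\frac{\cE(G\cap S_A,P_{A'})}{a_k}\quad\text{for }m'-m\in I_k,\qquad q\,\cE(G\cap S_A,P_0)\quad\text{for }-m\in I_k.\]

\begin{lem}\label{lem:rec}
For $1\le k\le n$ we have $M_k\le144a_{k-1}M_{k-1}$.
\end{lem}

\begin{proof}[Proof of Proposition~\ref{prop:upper}, assuming Lemma~\ref{lem:rec}]
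Let $\Lambda=B(0,2^nK^6)$. Decompose the seeding move into single flips, and apply Cauchy--Schwarz, \eqref{eq:reach} and Lemma~\ref{lem:pebble}. Since $\hat c_z$ is increasing, this gives
\[M_0\le\rho^{-1}e^{O(w\log^2K)}\cD_\Lambda(f).\]
As $1/\rho\le4^n$, we have $\prod_{k<n}144a_k\le2^{n^2+O(n\log K)}$. Let $A$ be the level $n$ block of index $(-2n,-2n)$. Then
\[\mu(\1_{G\cap S_A}\var_0f)\le M_n\le2^{n^2+O(n\log K+w\log^2K)}\cD_\Lambda(f).\]

We apply Lemma~\ref{lem:MT} with direction $u_*$, $F_1=G_1$ and $F_2=G_2\cap S_A$. The first event depends on $K^{O(1)}$ sites and fails with probability smaller than any power of $1/K$. The second depends on $4^nK^{O(1)}$ sites. It fails with probability at most $4^nK^{O(1)}2^{-K/3}$, since each cell has $K$ ports which are clear independently, and $4^n\rho\ge K^2$. Summing over translates yields the bound on $\trel$.

Finally, on $G\cap S_A$ the seeded port can be joined to $z_1$ by an open oriented path, through clear ports of cells whose successive indices differ by vectors in $[2,4]^2$. The path has $2^nK^{O(1)}$ steps, and bootstrap percolation performs each in time at most $K$. So $\tbp\le2^nK^{O(1)}$ w.h.p.
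\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rec}]
Let $A''$ be a block of relevant cells, and let $P$ be a move which neither reads nor alters these cells. We claim that
\begin{equation}\label{eq:three}
\cE(G\cap S_A,P)\le3(1+\|P\|)\,\cE(G\cap S_A,P_{A''})+3\|P_{A''}\|\,\cE(G\cap S_{A''},P).
\end{equation}
Let $\eta^1$, $\eta^2$ and $\eta^{12}$ result from applying $P_{A''}$, $P$ and both, with the same randomness. Go from $\eta$ to $\eta^2$ through $\eta^1$ and $\eta^{12}$. If $\eta\in G\cap S_A$, then $\eta^1\in G\cap S_{A''}$ and $\eta^2\in G\cap S_A$, by monotonicity. Bounding the densities of $\eta^1$ and $\eta^2$ gives \eqref{eq:three}.

Now take a pair $(A,A')$ appearing in $M_k$. The event $S_A$ is the union of the events of the four sub-blocks of $A$. Also $\cE(F,P_{A'})$ is at most the average of the same quantity over the four sub-blocks of $A'$. Given a sub-block of each, with indices $\tilde m$ and $\tilde m'$, let $A''$ have index $m''=\lfloor(\tilde m+\tilde m')/2\rfloor$. Its cells are relevant, and both $m''-\tilde m$ and $\tilde m'-m''$ lie in $I_{k-1}$. So \eqref{eq:three} gives
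\[\cE(G\cap S_A,P_{A'})\le36a_{k-1}^2M_{k-1},\]
and $a_{k-1}\le4a_k$. For $P_0$ the same argument, with $\tilde m'=0$, gives $q\,\cE(G\cap S_A,P_0)\le36a_{k-1}M_{k-1}$.
\end{proof}

Theorem~\ref{th:general} follows from \eqref{eq:BPlower}, \eqref{eq:apriori} and Propositions~\ref{prop:lower} and~\ref{prop:upper}.

\section{Application of Theorem~\ref{th:general}}\label{sec:appl}
In this section and the next, connectedness refers to the relation $|x-y|\le1$. Each $U\cup\{0\}$ is connected in this sense, so components of closures are still clusters, and Lemma~\ref{lem:AL} holds for $\Gamma=\varnothing$.

\begin{proof}[Proof of Theorem~\ref{th:type}]
Theorem~\ref{th:general} gives $\theta_-\le\theta_++O(\log K)$, so we prove the converse. Let $m=\lceil q^{-1}\log^2(1/q)\rceil$. Only the rules $\mathsf W_1\cup\mathsf N_1$ and $\mathsf W_1\cup\mathsf S_1$ are needed for the following two observations.

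First, let $m\le m'\le q^{-3}$. W.h.p.\ an infected vertical segment of $m$ sites generates a full square of side $m'$, within the next $q^{-6}$ columns and the $m'$ rows starting from its bottom. Indeed, w.h.p.\ each of these columns has an infection facing the segment, which lets it advance. Also w.h.p.\ each of these rows has an infection in every $q^{-2}$ consecutive columns, which lets it gain a row.

Second, let $Y$ be a finite connected set closed under these two rules. If two maximal vertical segments of $Y$ in consecutive columns touch, then the right one covers all the rows of the left one. So each segment touches at most one segment on its right. By connectedness exactly one touches none, and it covers all the rows of $Y$.

Suppose now that the origin is slow. Trace back, from the origin, the rules by which sites were infected. This yields a cluster in $B(0,RK)$ with more than $K$ sites. It contains a cluster $X$ of diameter in $[K^{1/3},3K^{1/3}]$.

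Assume that the vertical extent of $X$ is less than $m$. As $\pm e_1$ are stable, the complement of $2R$ consecutive columns is closed. So in a strip of $m$ rows and $K^{1/3}$ columns, every $2R$ consecutive columns contain an infection. For a given strip this has probability at most $\exp(-\Omega(K^{1/3})(1-q)^{2Rm})\le\exp(-K^{1/4})$.

Otherwise $X$ contains a cluster of vertical extent in $[m,3m]$. By the second observation, the process restricted to its bounding box infects a vertical segment of $m$ sites. By the first, with $m'=2w+1$, and the Harris inequality, this has probability at most $2\cdot2^{-\theta_+}$ for a given box and segment. The union bound gives
\[2^{-\theta_-}\le K^{O(1)}\big(2^{-\theta_+}+\exp(-K^{1/4})\big),\]
and the last term is negligible by \eqref{eq:apriori}.
\end{proof}

We use two sharp results from bootstrap percolation.

\begin{thm}[{\cite[Theorem 1.1]{Duarte}}]\label{th:Duarte}
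For the Duarte model on the torus of side $n$, the least $q$ at which the whole torus is infected with probability at least $1/2$ is $(1/8+o(1))(\log\log n)^2/\log n$.
\end{thm}

The \emph{modified two-neighbour model} has as rules the four pairs of orthogonal neighbours of the origin.

\begin{thm}[{\cite[Theorems 2(ii) and 4]{Hol}}]\label{th:Hol}
Let $\varepsilon>0$, let $B$ be large enough, and let $q$ be small. In the modified two-neighbour model, a rectangle with longer side in $[B/q,4B/q]$ is filled by its own infections with probability at most $\exp(-(\pi^2/3-\varepsilon)/q)$.
\end{thm}
This is stated in \cite{Hol} for squares. It extends to rectangles because one can be grown into a square of side $\lfloor4B/q\rfloor$ at cost $\exp(-O(Be^{-B})/q)$. In this model a connected set fills its bounding box. So for the three-corner model and for $\cU_{a,b}$, the bound applies to the event that the rectangle is the bounding box of a cluster.

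\begin{proof}[Proof of Corollary~\ref{cor}]
For the Duarte model, take a torus of side $n$ with $\log n\sim cq^{-1}\log^2(1/q)$. If $n^22^{-\theta_-}\to0$, then w.h.p.\ no site is slow and $\tbp>K$, so the torus is not filled. If $n\ge2^{\theta_+/2}K^2$, then w.h.p.\ some seeded site grows into a square of side $\lfloor q^{-3}\rfloor$, by the first observation above. Also w.h.p.\ every horizontal or vertical segment of that length contains an infection. The square then wraps around the torus and fills it row by row. Comparing with Theorem~\ref{th:Duarte} and using Theorem~\ref{th:type}, we get
\[\theta_\pm\log2\sim\log^2(1/q)/(4q).\]

For the three-corner model, a slow origin forces a cluster of diameter in $[B/q,3B/q]$ within distance $RK$. So $\theta_-\log2\ge(\pi^2/3-o(1))/q$. Conversely, grow a square from its bottom left corner, finding one infection in each new row and column. This gives
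\[2^{-\theta_+}\ge q\prod_{i\ge1}(1-e^{-qi})^2\ge qe^{-\pi^2/(3q)},\]
since $\int_0^\infty-\log(1-e^{-x})\,dx=\pi^2/6$. In both cases $\log\tau\sim(\theta_\pm\log2)^2/(4\log2)$.
\end{proof}

\section{Finitely many stable directions}\label{sec:finite}
Let $\cU=\cU_{a,b}$ and $\kappa=q^{1-a}\log(1/q)$. Theorem~\ref{th:finite} states that $\log\tau\sim\frac{\pi^2}{3q}\log_2\kappa$. Fix a small $\varepsilon>0$; implicit constants may now depend on it.

\subsection{Lower bound}
Take $B$ from Theorem~\ref{th:Hol} and set $k_0=\lfloor B/q\rfloor$. A \emph{droplet} is a cluster of diameter in $[k_0,3k_0]$. Define
\begin{align*}
&\ell_1=\ell_2=q^{-1}\log^2(1/q),&&\kappa'=q^{1-a}/\log^3(1/q)&&\text{if }a\ge2,\\
&\ell_1=q^{-3/2},\quad\ell_2=q^{-1}(\log\log(1/q))^2,&&\kappa'=\log(1/q)/(\log\log(1/q))^3&&\text{if }a=1.
\end{align*}
Here we use the norm $\|x\|=\max_i|x_i|/\ell_i$, in which droplets have diameter $o(1)$. Let $\Lambda=\{\|x\|\le\kappa'\}$. Note that $\log\kappa'\sim\log\kappa$ and $\ell_i\gg q^{-1}\log\kappa$.

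For finite $\xi$, let $m_i(\xi)$ be the least $i$-th coordinate of a site in a droplet of $\xi$. Adapting \cite{HM}, call a finite $\eta$ \emph{crossed} if, for some $\xi\subset\eta$ and $i\in\{1,2\}$, a component of $[\xi]$ of diameter at least $k_0$ has a site with $x_i<m_i(\xi)-\ell_i$. A configuration is \emph{$k$-good} if it is not crossed and has at most $k$ disjoint droplets. This property passes to subsets.

Legal flips preserve the closure. So along a legal path of uncrossed configurations, droplets exist either always or never, and $m_i$ never falls more than $\ell_i$ below its initial value.

Let $\phi$ be of the form $x_i/\ell_i-c$ or $c-\|x\|$. A \emph{$\phi$-path} is a sequence of finite configurations in $\{\phi\ge0\}$, changing by at most one flip at a time, in which all flips in $\{\phi\ge1\}$ are legal.

\begin{lem}\label{lem:depth}
Along a $k$-good $\phi$-path which starts without droplets, all droplets lie in $\{\phi<P_k\}$. Here $P_k=O(2^k)$ for the first form of $\phi$, and $P_k=O(k2^k)$ for the second.
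\end{lem}

\begin{lem}\label{lem:crossed}
We have $\mu(\eta\cap\Lambda\text{ is crossed})\le\exp(-\Omega(\min(\ell_1,\ell_2)))$. Moreover, the event $I=\{0\in[\eta\cap B(0,2k_0)]\}$ has probability $o(1)$.
\end{lem}

\begin{proof}[Proof of the lower bound in Theorem~\ref{th:finite}]
Let $\phi=\kappa'-\|x\|$, and let $n$ be the largest integer with $P_n\le\kappa'-1$. Then $n\ge(1-o(1))\log_2\kappa$, and we may decrease $n$ so that $n\sim\log_2\kappa$. By Theorem~\ref{th:Hol}, the BK inequality \cite{BK} and Lemma~\ref{lem:crossed}, $\eta\cap\Lambda$ fails to be $n$-good with probability at most $\exp(-n(\pi^2/3-2\varepsilon)/q)$. By \eqref{eq:stat}, w.h.p.\ it stays $n$-good up to time $t=\exp(n(\pi^2/3-3\varepsilon)/q)$.

Initially, w.h.p.\ $I$ fails and $\Lambda$ contains no droplet. The process restricted to $\Lambda$ is a $\phi$-path, so by Lemma~\ref{lem:depth} no droplet meets $\{\|x\|\le1\}$ up to time $t$. But a legal flip making $I$ occur produces a droplet in $B(0,2k_0)$, as in the proof of Proposition~\ref{prop:lower}. Hence $\tau_0\ge t$.
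\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:depth}]
Suppose that along any $k$-good legal path the minimum of $\phi$ over droplets falls at most $E_k$ below its initial value. We show that one can take $P_0=0$ and
\begin{equation}\label{eq:Pk}
P_k=2P_{k-1}+E_k+10.
\end{equation}
For the first form $E_k=1$, so $P_k=O(2^k)$. Apply this to the restriction of a legal path to a half-plane lying to the right of, or above, all initial droplets. It follows that droplets spread by $O(2^k)$ in every direction. So $E_k=O(2^k)$ for the second form, and \eqref{eq:Pk} gives $P_k=O(k2^k)$.

To prove \eqref{eq:Pk}, set $p=P_{k-1}$ and $D=p+E_k+8$. We claim that every configuration on the path which has droplets has one meeting $\{\phi<D\}$. Given the claim, the restriction of the path to $\{\phi\ge D+1\}$ is a $(k-1)$-good $(\phi-D-1)$-path. By induction all droplets lie in $\{\phi<D+2+p\}$, which is \eqref{eq:Pk}.

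If the claim fails, reverse the path. We obtain a $k$-good $\phi$-path $(\eta^j)$ which ends without droplets, while $\eta^0$ has droplets, all in $\{\phi\ge D\}$. Let
\[Z=\{p+2\le\phi\le p+7\},\qquad Z'=\{p+3\le\phi\le p+6\},\qquad Y^j=[\eta^j\cap Z]_Z.\]
Suppose that no droplet meets $Z$ up to step $j$. Then the components of $Y^0,\dots,Y^j$ have diameter less than $k_0$. A flip can alter only components which come within distance $R$ of the complement of $Z$. So the components meeting $Z'$ are the same at all these steps.

Let $J$ be the union of $\{\phi\ge p+4\}$ and of the components of $Y^0$ meeting $Z'\cap\{\phi\ge p+4\}$. Up to step $j$, no infected site of $J$ is adjacent to an infected site outside $J$. Hence the restriction of the path to $J$ is legal, and its restriction to $J^c$ is a $\phi$-path. The former always has a droplet, and its droplets stay in $\{\phi\ge p+8\}$. The latter is therefore $(k-1)$-good and starts without droplets, so its droplets stay in $\{\phi<p\}$. Thus all droplets of $\eta^j$ are at $\|\cdot\|$-distance at least $1$ from $Z$.

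Suppose that a droplet $X$ of $\eta^{j+1}$ meets $Z$. It must contain the newly infected site $s$, whose flip was allowed by some rule $U$. Then $X\cup(s+U)$ is a cluster of $\eta^j$, so it contains a droplet of $\eta^j$ at distance $o(1)$ from $Z$. This is impossible. By induction on $j$, the last configuration has a droplet, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:crossed}]
Each rule contains a horizontal and a vertical neighbour of the origin. So every row and column of the bounding box of a cluster contains an infection. For a given box with longer side $t\le5B/q$, this has probability at most $\pi_t=\min((qt)^t,e^{-ct})$, where $c=c(B)>0$. Thus $\mu(I)\le\sum_tO(t^3)\pi_t=o(1)$.

Suppose that $\eta\cap\Lambda$ is crossed for $i=1$ and a subset $\xi$. Put $m=m_1(\xi)$ and $Y=[\xi\cap\{x_1<m\}]$. The components of $Y$ have diameter less than $k_0$. Call a column \emph{active} if it contains $a$ consecutive sites of $Y$.

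If $j<m$ and no column in $(j-b,j]$ is active, then $Y\cup\{x_1>j\}$ is closed. Indeed, any rule reaching to the right has a vertical arm of length $a$. All components of $[\xi]$ of diameter at least $k_0$ then lie in $\{x_1\ge j-k_0\}$. Since there is a crossing, $(j-b,j]$ contains an active column for every $j\in[m-\ell_1/2,m)$.

If $a=1$, an active column contains an infection of $\eta\cap\Lambda$. The height of $\Lambda$ is $o(q^{-1}\log(1/q))$, so $b$ given columns have no infection with probability $q^{o(1)}$. The crossing therefore has probability at most $\exp(-q^{-3/2+o(1)})$.

If $a\ge2$, start from $j=m-1$. Pick a component of $Y$ making a column of $(j-b,j]$ active, move $j$ just to the left of that component, and repeat. We obtain disjoint clusters whose boxes have longer sides $t_1,t_2,\dots\in[a,k_0]$, with $\sum_l(t_l+b)\ge\ell_1/2$. Given $j$ and $t_l$, there are $O(\kappa'\ell_2t_l^2)$ choices for the box. By the BK inequality the probability is at most
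\[q^{-O(1)}e^{-c\ell_1/4}\sum_{r\ge1}\Big(\sum_{t=a}^{k_0}O(\kappa'\ell_2t^2)\,\pi_te^{c(t+b)/2}\Big)^r.\]
The inner sum is $O(\kappa'\ell_2q^a)=o(1)$. The case $i=2$ is the same, with runs of $b\ge2$ sites in a row, since $\kappa'\ell_1q^b=o(1)$.
\end{proof}

\subsection{Upper bound}
For an event $E$ depending on a finite set $V$, let
\[\cV(V,E)=\mu\big(\1_E\var_V(f\mid E)\big).\]
Let $\gamma(V,E)$ be the least $\gamma\ge1$ such that $\cV(V,E)\le\gamma\cD_V(f)$ for all $f$. We use the two-block inequality of \cite{CMRT}. If $V,V'$ are disjoint, $E,F$ depend on $V$, and $E'$ depends on $V'$, then
\begin{equation}\label{eq:two}
\cV(V\cup V',E\cap E')\le\frac2{\mu(F\mid E)}\Big(\cV(V,E)+\mu\big(\1_F\1_{E'}\var_{V'}(f\mid E')\big)\Big).
\end{equation}
To see this, decompose the variance by first averaging over $V$, and compare $\mu_V(f\mid E)$ with $\mu_V(f\mid E\cap F)$.

Below, $V$ is a rectangle with sides at least $b$, and $E$ is a nonempty increasing event on $V$. For an axis direction $e$, let $V(l)$ be the union of $V$ and the next $l$ lines in direction $e$. An \emph{$r$-run} is a set of $r$ consecutive infections in a line.

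\begin{lem}\label{lem:ext}
\begin{enumerate}
\item[(i)] Let $I$ be a segment of the first line in direction $e$. Let $E'$ be the event that $I$ contains an $r$-run, where $r\le b$ is at least the difficulty of $e$. Then
\[\gamma(V\cup I,E\cap E')\le(|I|/q)^{O(1)}\gamma(V,E).\]
\item[(ii)] Let $e\in\{e_1,e_2\}$. Let $E(l)$ be the event that $E$ occurs and each of the $l$ new lines has an infection. With $p(l)=\mu(E+le\mid E(l))$,
\[\gamma(V(l),E(l))\le(|V|/q)^{O(1)}\gamma(V,E)\prod_{j\ge0:\,2^j<l}\frac4{p(2^j)}.\]
\item[(iii)] Let $e\in\{e_1,e_2\}$, and let $r$ be the difficulty of $-e$. Let $E\langle l\rangle$ be the event that $E$ occurs and each new line has an $r$-run. Then
\[\gamma(V(l),E\langle l\rangle)\le\Big(\frac{l|V|}{q\mu(E)}\Big)^{O(1)}\gamma(V,E).\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $\tilde c_x$ indicate that $I$ has an $r$-run immediately on one side of $x$. Flips with $\tilde c_x=1$ can shift a run by one site, leaving any desired state behind it. To go from $\omega$ to $\omega'$ in $E'$, carry a run of $\omega$ to one end of $I$, sweep it across while writing $\omega'$, and bring it back to a run of $\omega'$. Outside a window of $r+1$ sites, every intermediate state consists of an initial piece of $\omega'$ followed by a final piece of $\omega$. The canonical path bound gives
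\[\mu_I(E')\var_I(f\mid E')\le(|I|/q)^{O(1)}\sum_{x\in I}\mu_I(\tilde c_x\var_xf).\]
If $\tilde c_x=1$ and $b$ suitable sites of $V$ are infected, then $c_x=1$. Applying \eqref{eq:two} with $V'=\{x\}$ and this last event as $F$, we get
\[\mu(\1_E\tilde c_x\var_xf)\le2q^{-b}\big(\cV(V,E)+\mu(c_x\var_xf)\big).\]
Conclude by tensorisation over $V$ and $I$.

(ii) Write $\gamma_l=\gamma(V(l),E(l))$. Apply \eqref{eq:two} to $V(l)$ and the next $l'$ lines, with $F=E+le$. The last term is at most $\cV(V(l')+le,E(l')+le)$. So $\gamma_{l+l'}\le2(\gamma_l+\gamma_{l'})/p(l)$. Iterate with $l=2^j\ge l'$, and use (i) for $\gamma_1$.

(iii) For $0\le i\le j$, let $E_{i,j}$ be the event that $E+ie$ occurs and all lines of $V(j)$ outside $V+ie$ have $r$-runs. Its probability does not depend on $i$. Put $g_{i,j}=\mu_{V(j)}(f\mid E_{i,j})$. Let $I_j=V(j+1)\setminus V(j)$, and let $E_j'$ be the event that $I_j$ has an $r$-run. The martingale decomposition of the variance gives
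\[\cV(V(l),E\langle l\rangle)\le\cV(V,E)+\sum_{j<l}\mu(E_{0,j})\,\mu\big(\1_{E'_j}\var_{I_j}(g_{0,j}\mid E'_j)\big).\]
Write $g_{0,j}=g_{j,j}+\sum_{i<j}(g_{i,j}-g_{i+1,j})$. By convexity, the contribution of $g_{j,j}$ is bounded by (i) for $V+je$.

The events $E_{i,j}$ and $E_{i+1,j}$ differ only on $W=(V+ie)\cup(V+(i+1)e)$. There they are events $A,A'$ of the form treated in (i), for the directions $e$ and $-e$. Averaging over $A\cap A'$, we find
\[\mu\big((\mu_W(f\mid A)-\mu_W(f\mid A'))^2\big)\le\frac{2\cV(W,A)+2\cV(W,A')}{\mu(A\cap A')}.\]
By the Harris inequality, $\mu(A\cap A')\ge(q^r\mu(E))^2$. By Jensen's inequality, the left side bounds $\mu(E_{0,j})\mu((g_{i,j}-g_{i+1,j})^2)$. Cauchy--Schwarz and (i) complete the proof.
\end{proof}

Set $s_0=b$ and $s_{k+1}=\lceil(1+\varepsilon)s_k\rceil$. Start from the fully infected square $[0,b)^2$. Pass from $[0,s_k)^2$ to $[0,s_{k+1})^2$ by two extensions of type (ii), first to the right and then upwards. Each resulting event asks for an infection in each of a family of disjoint \emph{segments}. There is one in each column and one in each row of index $i\ge b$, with length between $i/(1+\varepsilon)$ and $2i$. So each of these events has probability at least
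\begin{equation}\label{eq:rho}
\rho:=q^{b^2}\prod_{i\ge1}\big(1-e^{-qi/(1+\varepsilon)}\big)^2\ge q^{b^2}e^{-(1+\varepsilon)\pi^2/(3q)}.
\end{equation}

\begin{lem}\label{lem:p}
Let $(V,E)$ be one of these pairs, with longer side $s$, and let $e\in\{e_1,e_2\}$. Then $p(l)\ge\rho$ for all $l$. If $l\le\min(s,1/q)$, then
\[p(l)\ge q^{b^2}\exp\Big(-O(l)\log\frac{2\max(s,1/q)}{l}\Big).\]
\end{lem}
\begin{proof}
The first bound is the Harris inequality. For the second, write $E+le=A\cap A'$. Here $A'$ concerns the translates of the initial square and of the segments of index less than $4l$, and $A$ concerns the other segments. By the Harris inequality $p(l)\ge\mu(A')\mu(A\mid E(l))$, and $\mu(A')\ge q^{b^2}(\Omega(ql))^{8l}$.

Given $E(l)$, the segments and the new lines are independent. A subset making up a fraction $\lambda$ of one of them has an infection with probability at least $\lambda$. A segment of index $i\ge4l$ parallel to $e$ overlaps its translate in a fraction at least $1-2l/i$. These fractions multiply to at least $\exp(-O(l)\log(2s/l))$.

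Let $\sigma(i)$ be the length of the segment or new line of index $i$ perpendicular to $e$. It is nondecreasing, and lies in $[2l,s]$ for $i\ge4l$. The translate of the segment of index $i$ makes up a fraction $\sigma(i)/\sigma(i+l)$ of the one of index $i+l$. The product of these fractions telescopes, and is at least $(l/s)^l$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{th:finite}]
Let $H=\lceil Cq^{-a}\log(1/q)\rceil$ with $C$ large, so that $qH=\Theta(\kappa)$. Let $s_*$ be the first $s_k$ exceeding $q^{-1}\log(qH)$, and let $(V^1,E^1)$ be the pair with $V^1=[0,s_*)^2$.

By Lemmas~\ref{lem:ext}(ii) and~\ref{lem:p}, an extension at scale $s\le1/q$ increases $\log\gamma$ by $O(s\log(2/(qs))+\log^2(1/q))$. One at scale $s\in(1/q,s_*]$ increases it by $O(q^{-1}\log(qs_*))$. As the scales grow geometrically,
\[\log\gamma(V^1,E^1)=O\big(q^{-1}\log^2(qs_*)\big)=o(q^{-1}\log\kappa).\]

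Extend upwards to height $H$ by (ii), obtaining $(V^2,E^2)$. At most $\log_2(qH)+1$ of the dyadic lengths exceed $1/q$, and each of these costs $4/\rho$. The shorter ones add $O(q^{-1}\log(qs_*))$ to $\log\gamma$. So \eqref{eq:rho} gives
\begin{equation}\label{eq:main}
\log\gamma(V^2,E^2)\le(1+\varepsilon+o(1))\frac{\pi^2}{3q}\log_2\kappa.
\end{equation}
By the choice of $s_*$, we have $\mu(E^2)\ge\rho(1-e^{-qs_*})^H\ge e^{-O(1/q)}$.

Next extend to the right to width $\lceil q^{-b-2}\rceil$ by (iii), obtaining $(V^3,E^3)$. By the choice of $H$, w.h.p.\ all the new columns have $a$-runs, so $\mu(E^3)\ge e^{-O(1/q)}$.

Finally, let $\Lambda$ consist of $\lceil e^{1/q}/\mu(E^3)\rceil$ translates of $V^3$ stacked vertically, plus one more row on top, whose rightmost site is the origin. Let $F$ be the event that every row of $\Lambda\setminus\{0\}$ has a $b$-run and that $E^3$ occurs in one of the translates. Then $|\Lambda|\le e^{O(1/q)}$ and $\mu(F^c)\le e^{-\Omega(q^{-2})}$. So Lemma~\ref{lem:MT} applies, with direction $e_2$ and $F_1=F_2=F$.

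For each translate, extend upwards by (iii), and then add the top row without the origin by (i). Add the origin by \eqref{eq:two}, asking for $-e_1$ and $-e_2$ to be infected. Summing over the translates gives
\[\mu(\1_F\var_0f)\le e^{O(1/q)}\gamma(V^2,E^2)\cD_\Lambda(f).\]
Hence $\trel\le e^{O(1/q)}\gamma(V^2,E^2)$, and \eqref{eq:main} concludes the proof.
\end{proof}

\appendix
\section{Bounds on clusters}\label{app:A}
We return to the setting of Section~\ref{sec:lower}.

\begin{lem}\label{lem:swallow}
Let $\Gamma$ be a $\lambda$-region with $\lambda\in\{0,\delta\}$, let $A$ be a set of at most $k$ points, and let $r\ge1$. There is a $(\lambda+\delta)$-region $\Gamma'\supset\Gamma$ such that each ball $B(a,r)$, $a\in A$, is either inside $\Gamma'$ or disjoint from it. Every point of $\Gamma'\setminus\Gamma$ is within distance $O(kr)$ of both $A$ and $\Gamma$.
\end{lem}
\begin{proof}
While some ball $B(a,r)$ meets the current region without lying in it, add the cone
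\[\{x:h(x)\le h(a)+Cr-(\lambda+\delta)|x^\perp-a^\perp|\},\]
which contains the ball if $C$ is large. This happens at most $k$ times. Let $g$ define $\Gamma$, and set $\Delta(x)=h(x)-g(x^\perp)$. On the cone we have $\Delta(x)\le \Delta(a)+Cr-\delta|x^\perp-a^\perp|$. So each step raises the supremum of $\Delta$ by $O(r)$, and $|\Delta(a)|=O(kr)$ for each centre used. A point of the cone outside $\Gamma$ thus has $0<\Delta(x)=O(kr)$ and $|x^\perp-a^\perp|=O(kr)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
By Lemma~\ref{lem:AL}, it suffices to show that a finite $\Gamma$-cluster $X$ with $k$ infections has diameter $O(k^3)$. Indeed, one of diameter in $[d,3d]$ then has $\Omega(q^{-1/12})$ infections, so all its sites are dense.

Let $A=\eta\cap X$. We first recall the covering argument of \cite{BSU}. Every open semicircle contains a stable direction, so there is a convex polygon $P$ all of whose homothetic copies are closed. Cover each point of $A$ by a copy of $P$. Whenever two copies, of ratios $s$ and $t$, are within distance $2R$, replace them by one of ratio $s+t+O(1)$ containing both. The final union is closed, so $[A]$ lies within distance $Ck$ of $A$. This settles the case $\Gamma=\varnothing$.

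Otherwise apply Lemma~\ref{lem:swallow} with $r=Ck+2R$. The region $\Gamma'$ is closed, and $[A]\setminus\Gamma'$ is at distance greater than $2R$ from it. So $\Gamma'\cup[A]$ is closed, and it contains $X$. Hence $X$ lies within distance $O(k^2)$ of $A$. Being connected, it has diameter $O(k^3)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:marked}]
Let $\xi=\eta\cap B(z,K^4)$, and let $A$ be the set of at most $N$ points given by tameness. For $r\ge4K^2$, let $\Gamma$ be the $\delta$-region obtained from Lemma~\ref{lem:swallow} applied to $H_z$, $A$ and $r$. Let $Y=[\Gamma\cup\xi]\setminus\Gamma$.

Suppose that $Y$ has a component of diameter at least $K^2$. It contains a $\Gamma$-cluster $X\subset B(z,2K^4)$ of $\xi$ with diameter in $[K^2,3K^2]$. By Lemma~\ref{lem:dense}, $X\subset B(a,3K^2+6d)$ for some $a\in A$. The ball $B(a,r)$ is not inside $\Gamma$, so it is disjoint from $\Gamma$. Therefore
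\begin{equation}\label{eq:large}
X\text{ is a large cluster, at distance at least }r-3K^2-6d\text{ from }\Gamma.
\end{equation}

(ii) Take $r=2K^3$. Suppose that all components of $Y$ have diameter less than $K^2$. Since $Z_z\subset(\Gamma\setminus H_z)\cup Y$ is connected, each of its sites is then within distance $K^2+R$ of $\Gamma\setminus H_z$, hence within distance $O(NK^3)$ of $A$. This forces $\diam Z_z=O(N^2K^3)<K^4/2$, contrary to the hypothesis. So \eqref{eq:large} holds. The sites of $X$ are marked. They are at distance greater than $K^3$ from $H_z$, so they are higher than $z$.

(i) Take $r=4K^2$. Then $\Gamma$ lies within distance $O(NK^2)$ of $H_z$, so it avoids $B(z,2K^2)$. The set $Z_z$ has a connected subset of diameter at least $K^2$ inside that ball, and this subset lies in $Y$. So \eqref{eq:large} holds.

As $K^2\gg NK$, some $x\in X$ is at distance greater than $3RK$ from $A$. The ball $B'=B(x,2RK)$ then contains no dense site. If all of $X\cap B(x,RK)$ were infected by time $K$, the component of $x$ in $[\eta\cap B']_{B'}$ would have diameter at least $d$. This contradicts Lemma~\ref{lem:dense}. So some site of $X$ has infection time in $(K,|X|]$. Tracing back, we find a slow site within distance $R|X|=O(K^4)$ of it.
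\end{proof}

\section{Bound on growth}\label{app:B}
This appendix proves Lemma~\ref{lem:growth}, using the quasi-stable directions and helping sets of \cite{BSU,BDMS}.

Consider an infected polygon whose outer normals are the elements of $\cS$ and whose sides have length $\Omega(s)$. Push the side with normal $u$ out to the next lattice line, and call the added sites the \emph{new line}. Let $v$ be a neighbour of $u$ in $\cS$, and suppose that the open arc between them is unstable. No element of a rule changes the sign of its scalar product along this arc. So some rule lies in $\{x:\langle x,u\rangle\le0,\ \langle x,v\rangle\le0\}$. By this rule, $R$ consecutive infections on the new line, far from its ends, spread all the way to the end adjacent to the side $v$. Stability is constant on each arc, so this applies to every arc in the right semicircle.

Let $u\in\cS$ have positive first coordinate. If $u$ is unstable, the middle of the new line is infected at once. Otherwise there is a set $Z$ with $|Z|\le\alpha$ such that $X=[\bbH_u\cup Z]\setminus\bbH_u$ is infinite. By stability $X$ lies in a strip, so it has infinitely many sites on some lattice line orthogonal to $u$. Enlarging the half-plane and translating, we may assume that this is the first line outside $\bbH_u$.

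Follow this line in a direction containing infinitely many sites of $X$. Beyond $Z$, the part of $X$ in a transversal slab of width $O(R)$ generates, together with $\bbH_u$, all of $X$ further on. By the pigeonhole principle, two such parts which meet the line are translates of each other along it. Each is generated from $Z$, or from the previous part, in boundedly many steps. So a translate of $Z$ placed along a long side infects an arithmetic progression on the new line, with a fixed step $p$. This uses only sites at bounded distance from the line, and continues to within bounded distance of the corner.

Suppose that the middle third of the side carries an infected translate of $Z$ in each residue class modulo $p$. Then the new line acquires $R$ consecutive infections, and so is filled. Each class has $\Omega(s)$ disjoint candidates, so this fails with probability $O(e^{-\Omega(q^\alpha s)})$. A bounded number of pushes of these sides covers $D_s+e_1$. This proves the first inclusion in \eqref{eq:steps}.

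For the second, repeat this $T+C'$ times, with $C'$ a large constant, to infect $D_s+[0,T+C']e_1$. The row above contains $R$ consecutive infections with abscissas in $[0,T/2]$, except with probability $\exp(-\Omega(q^RT))\le e^{-q^\alpha w}$. They spread to the right end of that row. The infected set now contains $D_s+e'$, because $\langle e',u\rangle\le(T+C')\langle e_1,u\rangle$ for all $u\in\cS$ with positive first coordinate, and $\langle e',u\rangle\le0$ for those with negative first coordinate.

Finally, $[\bbH_{u_*}]=\Z^2$ since $u_*$ is unstable. So a site at any given distance in front of the middle of the side $u_*$ of $D_w$ is infected in a bounded number of steps, once $w$ is large. This provides $z_*$.\qed

\begin{thebibliography}{99}\small
\bibitem{AL} M. Aizenman and J. L. Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988), 3801--3813.
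\bibitem{Ben} C. H. Bennett, \emph{Time/space trade-offs for reversible computation}, SIAM J. Comput. \textbf{18} (1989), 766--776.
\bibitem{BK} J. van den Berg and H. Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. \textbf{22} (1985), 556--569.
\bibitem{Duarte} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith, \emph{The sharp threshold for the Duarte model}, Ann. Probab. \textbf{45} (2017), 4222--4272.
\bibitem{BDMS} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith, \emph{Universality for two-dimensional critical cellular automata}, Proc. Lond. Math. Soc. \textbf{126} (2023).
\bibitem{BSU} B. Bollob\'as, P. Smith and A. Uzzell, \emph{Monotone cellular automata in a random environment}, Combin. Probab. Comput. \textbf{24} (2015), 687--722.
\bibitem{CMRT} N. Cancrini, F. Martinelli, C. Roberto and C. Toninelli, \emph{Kinetically constrained spin models}, Probab. Theory Related Fields \textbf{140} (2008), 459--504.
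\bibitem{CFM} P. Chleboun, A. Faggionato and F. Martinelli, \emph{Relaxation to equilibrium of generalized East processes on $\Z^d$: renormalization group analysis and energy-entropy competition}, Ann. Probab. \textbf{44} (2016), 1817--1863.
\bibitem{CDG} F. Chung, P. Diaconis and R. Graham, \emph{Combinatorics for the East model}, Adv. Appl. Math. \textbf{27} (2001), 192--206.
\bibitem{DCH} H. Duminil-Copin and I. Hartarsky, \emph{Sharp metastability transition for two-dimensional bootstrap percolation with symmetric isotropic threshold rules}, arXiv:2303.13920.
\bibitem{Har} I. Hartarsky, \emph{Refined universality for critical KCM: upper bounds}, arXiv:2104.02329.
\bibitem{HM} I. Hartarsky and L. Mar\^ech\'e, \emph{Refined universality for critical KCM: lower bounds}, arXiv:2011.06952.
\bibitem{HMaT} I. Hartarsky, L. Mar\^ech\'e and C. Toninelli, \emph{Universality for critical KCM: infinite number of stable directions}, Probab. Theory Related Fields \textbf{178} (2020), 289--326.
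\bibitem{HMT} I. Hartarsky, F. Martinelli and C. Toninelli, \emph{Universality for critical KCM: finite number of stable directions}, Ann. Probab. \textbf{49} (2021), 2141--2174.
\bibitem{FA} I. Hartarsky, F. Martinelli and C. Toninelli, \emph{Sharp threshold for the FA-2f kinetically constrained model}, arXiv:2012.02557.
\bibitem{HT} I. Hartarsky and C. Toninelli, \emph{Kinetically constrained models}, SpringerBriefs in Mathematical Physics \textbf{53}, arXiv:2412.13634.
\bibitem{Hol} A. E. Holroyd, \emph{Sharp metastability threshold for two-dimensional bootstrap percolation}, Probab. Theory Related Fields \textbf{125} (2003), 195--224.
\bibitem{Kra} R. Kr\'alovi\v{c}, \emph{Time and space complexity of reversible pebbling}, RAIRO Theor. Inform. Appl. \textbf{38} (2004).
\bibitem{Mar} L. Mar\^ech\'e, \emph{Combinatorics for general kinetically constrained spin models}, SIAM J. Discrete Math. \textbf{34} (2020), 370--384.
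\bibitem{MaMT} L. Mar\^ech\'e, F. Martinelli and C. Toninelli, \emph{Exact asymptotics for Duarte and supercritical rooted kinetically constrained models}, Ann. Probab. \textbf{48} (2020), 317--342.
\bibitem{MMT} F. Martinelli, R. Morris and C. Toninelli, \emph{Universality results for kinetically constrained spin models in two dimensions}, Comm. Math. Phys. \textbf{369} (2019), 761--809.
\bibitem{MT} F. Martinelli and C. Toninelli, \emph{Towards a universality picture for the relaxation to equilibrium of kinetically constrained models}, Ann. Probab. \textbf{47} (2019), 324--361.
\end{thebibliography}
\end{document}
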